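# Wave–Klein–Gordon systems with the null condition in three dimensions: global existence, sharp lifespan and blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study general quasilinear wave–Klein–Gordon systems in $\mathbb R^{1+3}$. The null condition is imposed only on the wave–wave terms of the wave equations. All other terms are allowed, including those with undifferentiated wave components. We prove that small solutions with compactly supported data exist up to time $\exp(c\varepsilon^{-2})$, and that this is sharp. We prove global existence under an algebraic condition on the resonant feedback between the two kinds of components. Blow-up examples show that no part of this condition can be dropped.

## 1. Results

### 1.1 The problem

Let $\Box=\partial_t^2-\Delta$, $w=(u,v)\in\mathbb R^p\times\mathbb R^q$, and $m=\operatorname{diag}(m_1,\dots,m_q)$ with $m_k>0$. Consider
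$$
\Box u=\mathcal N^W,\qquad (\Box+m^2)v=\mathcal N^K,\qquad 
(\mathcal N^W,\mathcal N^K)=F(w,\partial w)-G^{\alpha\beta}(w,\partial w)\partial_\alpha\partial_\beta w. \tag{1}
$$
Here $F$ and $G$ are smooth and vanish at the origin to second and first order respectively. The $G^{\alpha\beta}=G^{\beta\alpha}$ are symmetric matrices. The data are $(w,\partial_tw)|_{t=0}=\varepsilon(w_0,w_1)$ with $w_0,w_1\in C_c^\infty$, and $T_\varepsilon$ is the lifespan of the smooth solution.

Split the quadratic parts of $\mathcal N^W$ and $\mathcal N^K$ by type:
$$
Q^W_{uu}[u]+Q^W_{uv}[u,v]+Q^W_{vv}[v],\qquad Q^K_{uu}[u]+Q^K_{uv}[u,v]+Q^K_{vv}[v].
$$
The null condition concerns only the first of these six pieces.

**(N)** Each component of $Q^W_{uu}$ is a sum of terms $A^{\alpha\beta}\partial_\alpha u_k\partial_\beta u_l$, $A^{\alpha\beta\mu}\partial_\mu u_k\partial_\alpha\partial_\beta u_l$ and $c\,u_k\Box u_l$, where $A^{\alpha\beta}\xi_\alpha\xi_\beta=A^{\alpha\beta\mu}\xi_\alpha\xi_\beta\xi_\mu=0$ for null $\xi$.

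### 1.2 Previous results

Ma [1, Theorem 3.1] obtains global existence under (N) when no quadratic term contains an undifferentiated $u$. This is the hypothesis used in the proof in [1]. The indices as printed there would allow $u\,\partial v$, which Theorem 3(b) below rules out. The other main global existence results known to us are these.

- Georgiev [2] assumed a strong null condition. Katayama [3] assumed (N) and allowed an undifferentiated $u_k$ in the quadratic terms only if the equation for $u_k$ has a right side in divergence form. His condition is weakened in [4] for compactly supported data.
- LeFloch and Ma [5] developed the theorem of [1]. They excluded $uv$ and $u\,\partial v$, suggesting that such terms may cause blow-up [5, §1.2].
- LeFloch–Ma [6], Wang [7] and Ionescu–Pausader [8] treated the scalar model with sources $v^2$, $\partial v\,\partial v$ and couplings of the type $u\,\partial^2v$, $uv$.
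- For a semilinear scalar pair, Dong and Wyatt [9] allowed $uv$ in both equations and $u\,\partial v$ in the wave equation. See [11] for noncompact data. Dong [10] allowed all mixed semilinear terms, but no $v$–$v$ source.
- Ma and Zhang [12] treated a class with specific nonlinearities under a "nonlinear damping condition", which exploits the sign of the Klein–Gordon source in the wave equation.

### 1.3 New results

**Theorem 1.** Assume only (N). Then there is $c>0$ such that $T_\varepsilon\ge\exp(c\varepsilon^{-2})$ for all small $\varepsilon$.

For global existence we attach three algebraic objects to (1). Let
$$\mathbb H=\{y\in\mathbb R^4:y_0=(1+y_1^2+y_2^2+y_3^2)^{1/2}\}.$$
Take $y\in\mathbb H$, $a\in\mathbb C^q$, and $U\in\mathbb R^p$, regarded as a constant function.

- The *mean source* $\mathcal S(y,a)\in\mathbb R^p$ is the mean value of $Q^W_{vv}$ on the plane wave $v_k=\operatorname{Re}(a_ke^{im_ky_\alpha x^\alpha})$. A monomial $\partial^Iv_k\,\partial^{I'}v_l$ contributes $\frac12\operatorname{Re}\big[(im_ky)^Ia_k\overline{(im_ly)^{I'}a_l}\,\big]$ if $m_k=m_l$, and $0$ otherwise.
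- The *cubic source* is $\mathcal T(U)=F_3^W(U)+Q^W_{uv}\big[U,m^{-2}Q^K_{uu}[U]\big]$. Here $F_3^W(U)$ is the cubic Taylor term of the wave part of $F((U,0),0)$.
- Write $Q^K_{uv}[U,v]=P(U,\partial)v$, where $P$ is a matrix of differential operators of order at most two. The *resonant coupling* is the matrix with entries $\mathcal M_{kl}(y,U)=(2im_k)^{-1}P_{kl}(U,im_ly)$ if $m_k=m_l$, and $0$ otherwise.

**(F)** There are a closed convex cone $\mathcal C\subset\mathbb R^p$ containing $0$ and Hermitian matrices $H(y)$, with $C^{-1}\le H(y)\le C$, such that for all $y\in\mathbb H$, $a\in\mathbb C^q$ and $U\in\mathcal C$,
$$
\text{(F1) }\ \mathcal S(y,a)\in\mathcal C,\qquad
\text{(F2) }\ \mathcal T(U)\in\mathcal C,\qquad
\text{(F3) }\ \operatorname{Re}\langle H(y)\mathcal M(y,U)a,a\rangle\le0.
$$

In words, the wave fields that the solution can generate do not amplify $v$.

**Theorem 2.** Assume (N) and (F). For small $\varepsilon$ the solution is global, and
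$$
|u|\lesssim\varepsilon\langle t\rangle^{-1},\qquad
|\partial u|\lesssim\varepsilon\langle t\rangle^{-1}\langle t-|x|\rangle^{-1/2},\qquad
|v|\lesssim\varepsilon\langle t\rangle^{-3/2}.
$$

**Corollary.** Under (N), small solutions are global in each of the following cases, with no restriction on the remaining terms.

1. The masses are distinct, and the equation for each $v_k$ contains no quadratic term $u_i\partial_\alpha v_k$.
2. The operator $P(U,\partial)$ is formally symmetric for every $U$. This holds whenever the quadratic part of (1) is the variational derivative of a cubic Lagrangian.
3. $\mathcal S\equiv0$.

*Proof.* In cases 1 and 2, $\mathcal M$ is skew-Hermitian, so take $\mathcal C=\mathbb R^p$ and $H=I$. In the Lagrangian case, $P$ is a diagonal block of the second variation at $(U,0)$, hence formally symmetric. In case 3 take $\mathcal C=\{0\}$. ∎

The systems of [1, 5] have $\mathcal M=0$. The scalar models of [6–9] fall under case 1, and that of [10] under case 3. The systems of [3] satisfy (F) with
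$$\mathcal C=\{U:U_k=0\text{ for the divergence-form components}\},$$
because a divergence vanishes on constants and has mean zero on plane waves. Theorem 2 thus covers all these nonlinearities. It also allows their interactions to occur together, in quasilinear systems of any size.

The next theorem gives semilinear systems with $Q^W_{uu}=0$, so that (N) holds, whose small solutions blow up. Let $D=\sum_a\alpha^a\partial_a+i\beta$, with the standard Dirac matrices, so that $D^2=\Delta-1$. Put $e(v)=v_t^2+|\nabla v|^2+v^2$.

**Theorem 3.**

(a) For $\psi\in\mathbb C^4=\mathbb R^8$, consider the purely quadratic system
$$\Box u=|\psi|^2,\qquad(\Box+1)\psi=(\partial_t-D)(u\psi).$$
Take data $u=u_t=0$, $\psi=\varepsilon(f,0,0,0)$, $\psi_t=-D\psi$, where $f\ne0$ is smooth, radial and supported in the unit ball. Then $T_\varepsilon\le\exp(C\varepsilon^{-2})$ for $0<\varepsilon\le1$. **Hence Theorem 1 is sharp.**

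(b) The scalar pair
$$\Box u=e(v)+u^3,\qquad\Box v+v=u\,\partial_tv$$
has no global smooth solution with zero data for $u$ and nonzero $C_c^\infty$ data for $v$.

(c) The same holds for
$$\Box u_1=e(v)+u_1^3,\qquad\Box u_2=u_1^3,\qquad\Box v+v=u_2\,\partial_tv.$$

In (b), $\mathcal S=y_0^2|a|^2$, $\mathcal T=U^3$ and $\mathcal M=y_0U/2$. The cone $\{0\}$ violates only (F1), and the cone $[0,\infty)$ violates only (F3). If the sign of $u\,\partial_tv$ is reversed, Theorem 2 gives global existence.

In (c), the cone $\mathbb R\times\{0\}$ violates only (F2). Deleting the cubic terms restores (F), so **cubic terms can destroy small-data global existence in three dimensions.**

To our knowledge, Theorems 1 and 3, and Theorem 2 in this generality, are new. Theorem 3 confirms the possibility raised in [5] for $u\,\partial v$.

**Scope.** We do not improve the assumptions on the data: [3, 8, 11] allow noncompact support, and [1, 5] use fewer derivatives. We do not claim that (F) is necessary for every individual system. We have not compared (F) with the precise hypotheses of [4, 12].

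**Credit for methods.** Damping by a signed source appears in [12], and matrix weights like $H$ appear in [17]. We use the hyperboloidal energy [1, 13, 14], integration along rays [6, 14], the boost hierarchy of [6] and the conformal energy of [15]. The algebraic normal forms go back to Shatah, Kosecki and Tsutsumi; we use them as in [3, 10, 16]. Section 4 uses John's positivity method, the test function method and Alinhac's ghost weight [18].

## 2. Preliminaries

### 2.1 Reduction and notation

Let the data be supported in $r=|x|\le B$, and move the initial time to $t_0=B+2$. The solution is then supported in $r\le t-2$. For small $\varepsilon$ it exists on $[t_0,t_0+2]$, where each of its derivatives is $O(\varepsilon)$.

Multiply $w$ by a smooth function of $t$ that vanishes for $t\le t_0$ and equals $1$ for $t\ge t_0+1$. The new $w$ solves (1) with an added source $f_0$. Throughout, $f_0$ denotes any smooth function supported in $\{t_0\le t\le t_0+1,\ r\le t-2\}$ whose derivatives of each order are $O(\varepsilon)$.

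All functions in Sections 2 and 3 are supported in $r\le t-2$. Set
$$
s=\sqrt{t^2-r^2},\qquad\gamma=t/s,\qquad L_a=x^a\partial_t+t\partial_a,\qquad\bar\partial_a=t^{-1}L_a.
$$
On the support,
$$s\ge2,\qquad 1\le\gamma\le s,\qquad t-r\approx s/\gamma.\tag{2}$$
We write $\|\cdot\|$ for the $L^2(dx)$ norm on the hyperboloid $\Sigma_s$ where $s$ is constant, and
$$|\phi|_*=\gamma^{-1}|\partial\phi|+|\bar\partial\phi|,\qquad E[\phi]=\big\||\phi|_*\big\|+\|\phi^K\|.$$
Here $\phi^K$ denotes the Klein–Gordon components of $\phi$, if any.

We use the standard local theory ([13, §§6.4, 7.7], [5, Chapter 11]). Smooth solutions are unique. A small solution defined for $s<s_1$ extends beyond $\Sigma_{s_1}$ if $\gamma^2|G|$ stays small and its derivatives up to a fixed order (ten suffices) stay bounded.

### 2.2 Linear estimates

Let $\mathcal Ef$ be the retarded solution of $\Box\phi=f$. The kernel of $\mathcal E$ is nonnegative. Write $\tau_\pm=t\pm r$. For radial $h$ supported in $r\le t$,
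$$
r\,\mathcal Eh=\frac14\int_{\tau_-}^{\tau_+}\!\int_0^{\tau_-}r'h\;d\tau_-'\,d\tau_+'.\tag{3}
$$

**Lemma 4.**

(i) For real $\lambda$, $\ \sup_{\Sigma_s}t^{3/2}\gamma^\lambda|\phi|\lesssim\sum_{|J|\le2}\|\gamma^\lambda L^J\phi\|$.

(ii) Suppose $\Box\phi+\operatorname{diag}(0,m^2)\phi+\Gamma^{\alpha\beta}\partial_\alpha\partial_\beta\phi=f+g$, where $g$ has only Klein–Gordon components. Suppose $\Gamma$ has the symmetries of $G$ and $|\Gamma|+|\partial\Gamma|\lesssim\eta/t$, with $\eta$ small. Then
$$E[\phi](s)\lesssim\sup_{\tau\le s}\|g\|+\int_1^s\big(\eta\tau^{-1}E[\phi]+\|f\|+\|\gamma^{-1}\partial_tg\|\big)\,d\tau.$$

(iii) $\|\gamma^{-1}\phi\|+s\|\bar\partial\phi\|+s\|\gamma^{-2}\partial\phi\|\lesssim\int_1^s\tau\|\Box\phi\|\,d\tau$.

(iv) If $|f|\le\gamma^{-9/4}s^{-3+\lambda}$ and $|\lambda|\le\frac18$, then $|\mathcal Ef|\lesssim t^{-1}(t-r)^\lambda$.

*Proof.* (i) For $\lambda=0$ this is the Sobolev inequality on hyperboloids ([13, Lemma 7.6.1], in the form of [5, Chapter 5]). Apply it to $\gamma^\lambda\phi$ and use $|L^J\gamma^\lambda|\lesssim\gamma^\lambda$.

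(ii) Multiply by $\partial_t\phi$ and integrate below $\Sigma_s$, using $dt\,dx=\gamma^{-1}ds\,dx$. The flat part gives a flux comparable to $E[\phi]^2$. By symmetry,
$$\Gamma^{\alpha\beta}\partial_\alpha\partial_\beta\phi\cdot\partial_t\phi=\partial_\alpha(\Gamma^{\alpha\beta}\partial_\beta\phi\cdot\partial_t\phi)-\tfrac12\partial_t(\Gamma^{\alpha\beta}\partial_\alpha\phi\cdot\partial_\beta\phi)+O(|\partial\Gamma||\partial\phi|^2).$$
The additional flux is $O(\eta E^2)$, since $\gamma^2\le t$. The bulk error is $O(\eta s^{-1}E^2)$ on each leaf. Finally write $g\cdot\partial_t\phi=\partial_t(g\cdot\phi^K)-\partial_tg\cdot\phi^K$. Apply Cauchy–Schwarz and divide by $\sup_{\tau\le s}E$.

(iii) In the coordinates $(s,x)$ one has $\partial_s=\gamma^{-1}\partial_t$ and
$$s\Box\phi=\partial_sX-s\sum_a\bar\partial_a^2\phi,\qquad X=s\partial_s\phi+2x^a\bar\partial_a\phi+2\phi.$$
Multiplying by $X$ and integrating in $x$ gives
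$$\tfrac12\tfrac d{ds}\big(\|X\|^2+s^2\|\bar\partial\phi\|^2\big)=s\int X\,\Box\phi\,dx.$$
This bounds $\|X\|+s\|\bar\partial\phi\|$. Hardy's inequality gives $\|\gamma^{-1}\phi\|\le s\|\phi/r\|\le2s\|\bar\partial\phi\|$. The definition of $X$ then bounds $s\|\gamma^{-1}\partial_s\phi\|$.

(iv) We have $|f|\lesssim\tau_+^{-21/8+\lambda/2}\tau_-^{-3/8+\lambda/2}$. By (3),
$$r|\mathcal Ef|\lesssim\tau_-^{5/8+\lambda/2}\int_{\tau_-}^{\tau_+}z^{-13/8+\lambda/2}dz\lesssim\tau_-^\lambda\min(1,r/\tau_-)\lesssim\tau_-^\lambda\,r/t.\qquad∎$$

### 2.3 Counting derivatives

The operator $Z=\partial^IL^J$ has *weight* $|Z|=|I|+5|J|$ and *rank* $j=|J|$. It commutes with $\Box$. Each $[L_a,\partial_\alpha]$ is a constant combination of translations. So any word in $\partial$ and $L$ is a combination of such $Z$, with the same number of $\partial$'s and no more boosts.

A *factor* is a component of some $Zw$, and it has the weight and rank of $Z$. A factor is

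- *bare* if it is a component of $L^Ju$;
- *low* if its weight is at most $59$;
- *admissible* if its weight is at most $100$ and its rank is at most $19$.

Let $\Phi$ be a smooth function of $\partial^{\le k}w$ that vanishes to order $n$ at the origin. By the chain rule and Taylor's formula, $Z\Phi$ is a sum of products of at least $n$ factors, with bounded coefficients as long as $\partial^{\le k}w$ is small. The factors come from terms $Z_i\partial^{\le k}w$ with $\sum|Z_i|\le|Z|$, and their ranks add up to at most $j$. If $|Z|\le99$ and $k\le4$, at most one factor in each product is not low.

## 3. Proof of Theorems 1 and 2

Fix
$$\delta=10^{-4},\qquad\kappa=20\delta,\qquad\theta=1/50.$$
Let $\eta=A\varepsilon$, where $A$ is large and $\varepsilon$ is so small that $\eta^2\le\varepsilon$. Implicit constants do not depend on $A$, $\varepsilon$ or $s_1$. Assume that for $s<s_1$,
$$
\begin{aligned}
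&\text{(B1)}&E[Zw]&\le\eta s^{(j+1)\delta},&&|Z|\le99,\\
&\text{(B2)}&\|\gamma^{-1}L^Ju\|&\le\eta s^{1/2+(j+1)\delta},&&j\le19,\\
&\text{(B3)}&|Zu|_*&\le\eta t^{-3/2},&&|Z|\le59,\\
&\text{(B4)}&|L^Ju|&\le\eta t^{-1}s^{j\delta},&&j\le11,\\
&\text{(B5)}&|Zv|&\le\eta\gamma^{-5/4}s^{-3/2+j\delta},&&|Z|\le59.
\end{aligned}
$$

**Proposition 5.** Assume (N). Assume also either (F) or $\eta^2\log s_1\le1$. Then (B1)–(B5) hold with $\eta$ replaced by $C\varepsilon$.

The bounds are trivial for $s\le2$. With $A=2C$, the proposition and the continuation criterion extend them to all $s$ under (F), and to $s<\exp(\eta^{-2})$ in general. Since $s\le t$, this gives the existence statements of Theorems 1 and 2. We now prove the proposition.

### Step 0. Products

By (B1) and (B2), an admissible factor $f$ of rank $j_1$ satisfies $\|\gamma^{-1}f\|\lesssim\eta s^{(j_1+1)\delta}$, with an extra factor $s^{1/2}$ if $f$ is bare.

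By (B3)–(B5) and (2), a low factor $g$ of rank $j_2$ satisfies
$$|g|\lesssim\eta t^{-1}s^{j_2\delta}.\tag{4}$$
If $g$ is a Klein–Gordon factor, then also $\gamma|g|\lesssim\eta s^{-3/2+j_2\delta}$.

Let $f$ be admissible and let $g,h$ be low. If the total rank of the product is at most $j\le19$ and $\sigma=(j+1)\delta$, it follows that
$$
\begin{aligned}
&\text{(P1)}&&\|fg\|\lesssim\eta^2s^{-1+\sigma}&&\text{unless $f$ is bare and $g$ is a wave factor},\\
&\text{(P2)}&&\|fg\|\lesssim\eta^2s^{-3/2+\sigma}&&\text{if both are Klein–Gordon factors},\\
&\text{(P3)}&&\|fgh\|\lesssim\eta^3s^{-3/2+\sigma},\\
&\text{(P4)}&&\|fg\|\lesssim\eta^2,\quad\|\gamma^{-1}\partial_t(fg)\|\lesssim\eta^2s^{-1+\sigma}&&\text{if $f$ is bare and $g$ is a wave factor}.
\end{aligned}
$$
For the last bound, note that $\partial_tf$ is admissible and not bare, and that $|\partial_tg|\lesssim\eta s^{-3/2}$ by (B3).

### Step 1. The energy bound (B1)

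For $|Z|\le99$,
$$\big(\Box+\operatorname{diag}(0,m^2)+G^{\alpha\beta}\partial_\alpha\partial_\beta\big)Zw=ZF-[Z,G^{\alpha\beta}\partial_\alpha\partial_\beta]w+f_0.$$
All factors on the right are admissible, and $|G|+|\partial G|\lesssim\eta/t$ by (4). The bounds (P1) and (P3) cover every product except the quadratic ones of type (P4).

In the Klein–Gordon equations, put the products of type (P4) into the term $g$ of Lemma 4(ii).

In the wave equations, (N) shows that such products arise only from $u_k\Box u_l$. They therefore combine into terms $Z_1u_k\,Z_2\Box u_l$ with $|Z_2|\le98$. Substituting $\Box u=\mathcal N^W+f_0$ makes these terms at least cubic, up to $f_0$, with admissible factors. So (P3) applies.

Lemma 4(ii) now gives $E[Zw]\lesssim\varepsilon+\eta^2s^\sigma\lesssim\varepsilon s^\sigma$.

### Step 2. The bounds (B2) and (B3)

Set $\tilde u=u+Q^W_{uv}[u,m^{-2}v]$. Apply $\Box$, and substitute the equations for $\Box u$ and $\Box v$, including in the terms $u_k\Box u_l$. The term $Q^W_{uv}[u,v]$ cancels, and we obtain
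$$\Box\tilde u=Q^W_{vv}[v]+\mathcal B+\mathcal R+f_0.\tag{5}$$
Here $\mathcal B$ consists of the first two types of terms in (N), together with the null forms $2Q^W_{uv}[\partial^\alpha u,m^{-2}\partial_\alpha v]$.

The term $\mathcal R$ is the sum of the cubic and higher part of $\mathcal N^W$, the terms $c\,u_k\mathcal N^W_l$, and
$$Q^W_{uv}[\mathcal N^W,m^{-2}v]+Q^W_{uv}[u,m^{-2}\mathcal N^K].$$
It is a smooth function of $\partial^{\le4}w$ that vanishes to third order. Its cubic monomials involving only undifferentiated $u$ add up to exactly $\mathcal T(u)$.

We have $\partial_\alpha=\xi_\alpha\partial_t+O(\bar\partial)$ with $\xi=(1,-x/t)$. The symbol of a null form is divisible by $\xi^\alpha\xi_\alpha=\gamma^{-2}$. Applying $\partial$ or $L$ to a null form gives a sum of null forms, by the Lorentz invariance of the null cone. Hence
$$
|Z\mathcal B|\lesssim\sum\Big(\big(\gamma^{-2}|\partial Z_1u|+|\bar\partial Z_1u|\big)|\partial Z_2w|+|\partial Z_1u||\bar\partial Z_2w|\Big)\lesssim\sum\gamma|Z_1u|_*|Z_2w|_*,\tag{6}
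$$
where $|Z_1|+|Z_2|\le|Z|+3$ and $j_1+j_2\le j$.

Let $|Z|\le95$. One of the $Z_i$ has weight at most $49$, and for it (B3) and (B5) give $\gamma|Z_iw|_*\lesssim\eta s^{-3/2+j_i\delta}$. Estimate the other by (B1). Together with (P2) and (P3), this yields
$$\|\Box Z\tilde u\|\lesssim\varepsilon s^{-3/2+\sigma}.$$
By Lemma 4(ii) and (iii),
$$E[Z\tilde u]\lesssim\varepsilon,\qquad\|\gamma^{-1}Z\tilde u\|+s\|\bar\partial Z\tilde u\|+s\|\gamma^{-2}\partial Z\tilde u\|\lesssim\varepsilon s^{1/2+\sigma}.\tag{7}$$
Every $L^J$ with $j\le19$ has weight at most $95$, and (P1) bounds $\|L^J(\tilde u-u)\|$. This improves (B2).

Apply Lemma 4(i) to the improved (B1) and (B2). Factors of weight at most $89$ satisfy
$$
|f|\lesssim\begin{cases}\varepsilon s^{-1+\kappa}&\text{always},\\ \varepsilon s^{-3/2+\kappa}&\text{if $f$ is not bare},\\ \varepsilon t^{-3/2}s^{\kappa}&\text{if $f$ is a Klein–Gordon factor}.\end{cases}\tag{8}
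$$
In particular,
$$|Z(\tilde u-u)|\lesssim\varepsilon^2t^{-3/2}s^{-1+2\kappa}\qquad(|Z|\le87).\tag{9}$$
Apply Lemma 4(i) to (7), and use (8), (9) and $\bar\partial=t^{-1}L$. For $|Z|\le80$ we get
$$|Zu|_*\lesssim\varepsilon t^{-3/2},\qquad\gamma^{-2}|\partial Zu|+|\bar\partial Zw|\lesssim\varepsilon t^{-3/2}s^{-1/2+\kappa}.\tag{10}$$
This improves (B3).

### Step 3. The bound (B4)

Put
$$\Lambda=\gamma^{-9/4}s^{-3-\theta},\qquad\omega=t^{-1}(t-r)^{-\theta}.$$
By Lemma 4(iv), $\mathcal E$ maps $O(\Lambda)$ to $O(\omega)$. By (2), $\omega\lesssim s^{-1-\theta}$ and $t^{-2}\omega\lesssim\Lambda$.

Let $j\le11$. The first inequality in (6), with (8) and (10), gives
$$|L^J\mathcal B|\lesssim\varepsilon^2\gamma^{-2}s^{-7/2+2\kappa}\lesssim\varepsilon^2\Lambda.\tag{11}$$
All factors in $L^JQ^W_{vv}$ and $L^J\mathcal R$ are low. By (B5) and (4), both expressions are $O(\eta^2\gamma^{-5/2}s^{-3+j\delta})$. So (5), (9) and Lemma 4(iv) give
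$$|L^Ju|\lesssim\eta^2t^{-1}s^{j\delta}+\varepsilon\omega.\tag{12}$$
This improves (B4).

### Step 4. Complex amplitudes

Let $y=(t,-x)/s\in\mathbb H$ and $\partial_\perp=y^\alpha\partial_\alpha=s^{-1}(t\partial_t+x^a\partial_a)$. Along each ray from the origin, $y$ and $\gamma=y_0$ are constant and $\partial_\perp=d/ds$. From $\partial_\perp=\gamma^{-1}\partial_t+(st)^{-1}x^aL_a$ we get
$$|\partial_\perp\phi|\lesssim|\partial\phi|+|L\phi|,\qquad\partial_\alpha\phi=y_\alpha\partial_\perp\phi+O(\gamma s^{-1}|L\phi|).\tag{13}$$
Also
$$\Box=\partial_\perp^2+3s^{-1}\partial_\perp-s^{-2}\Delta_{\mathbb H},\qquad|\Delta_{\mathbb H}\phi|\lesssim\sum_{|J|\le2}|L^J\phi|.\tag{14}$$
Indeed, $\Delta_{\mathbb H}=\sum L_a^2-\sum_{a<b}\Omega_{ab}^2$, with $\Omega_{ab}=t^{-1}(x^aL_b-x^bL_a)$.

For a Klein–Gordon factor $\phi$ of mass $\mu$ and weight at most $70$, define
$$\hat\phi=\phi-i\mu^{-1}\partial_\perp\phi.$$
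The equation, (8) and (14) give $\partial_\perp^2\phi=-\mu^2\phi+O(\varepsilon s^{-2+2\kappa})$. By (13),
$$\partial_\perp\partial_\alpha\phi=y^\beta\partial_\alpha\partial_\beta\phi=y_\alpha\partial_\perp^2\phi+O(\gamma^2s^{-1}|L\partial\phi|).$$
Thus $\widehat{\partial_\alpha\phi}=i\mu y_\alpha\hat\phi+O(\varepsilon\gamma^2s^{-2+2\kappa})$. Iterating once, for low $\phi$ we obtain
$$\widehat{\partial^I\phi}=(i\mu y)^I\hat\phi+O(\varepsilon\gamma^3s^{-2+2\kappa}),\qquad|I|\le2.\tag{15}$$

### Step 5. Under (F), the wave field stays near the cone

Let $d(U)=\operatorname{dist}(U,\mathcal C)$. We claim that
$$d(u)\lesssim\varepsilon\omega\lesssim\varepsilon s^{-1-\theta}.\tag{16}$$

Take a monomial $fg$ of $Q^W_{vv}$, whose factors have masses $\mu$ and $\nu$. Write
$$fg=X_++X_-,\qquad X_\pm=\tfrac12\big(fg\pm(\mu\nu)^{-1}\partial^\alpha f\,\partial_\alpha g\big).$$
By (4), $(\Box+\mu^2)\partial^{\le1}f$ and $(\Box+\nu^2)\partial^{\le1}g$ are $O(\varepsilon t^{-2})$. Also
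$$\partial^\alpha\partial^\beta f\,\partial_\alpha\partial_\beta g-\Box f\,\Box g=\partial_\beta(\partial^\alpha f)\,\partial_\alpha(\partial^\beta g)-\partial_\alpha(\partial^\alpha f)\,\partial_\beta(\partial^\beta g)=O(\varepsilon^2t^{-4}s^{2\kappa}).$$
To see the last bound, substitute $\partial_\alpha=\xi_\alpha\partial_t+O(t^{-1}L)$ in the outer derivatives. The leading terms cancel, and (8) bounds the rest. The product rule now gives
$$\Box X_\pm=-(\mu\mp\nu)^2X_\pm+O(\varepsilon\Lambda).$$
So $X_\pm$ is a constant multiple of $\Box X_\pm$ up to $O(\varepsilon\Lambda)$, except for $X_+$ when $\mu=\nu$. Summing over the monomials,
$$Q^W_{vv}=Q_{\rm res}+\Box Y+O(\varepsilon\Lambda),\qquad|Q_{\rm res}|+|Y|\lesssim\varepsilon^2t^{-3}s^{2\kappa},$$
where $Q_{\rm res}$ collects the exceptional terms.

For an exceptional term, (13) gives $X_+=\frac12\operatorname{Re}(\hat f\,\overline{\hat g})+O(\varepsilon^2\gamma^2s^{-4+2\kappa})$. By (15),
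$$Q_{\rm res}=\mathcal S(y,\hat v)+O(\varepsilon^2\gamma^5s^{-7/2+3\kappa}).$$
Use (F1) and $0\in\mathcal C$, and then take a geometric mean with exponents $\frac{15}{16}$ and $\frac1{16}$:
$$d(Q_{\rm res})\lesssim\varepsilon^2\min\big(\gamma^{-3}s^{-3+2\kappa},\gamma^5s^{-7/2+3\kappa}\big)\le\varepsilon^2\gamma^{-5/2}s^{-3-1/32+3\kappa}\le\varepsilon^2\Lambda.$$

Each term of $\mathcal R-\mathcal T(u)$ is at least quartic or contains a factor that is not bare. Therefore $|\mathcal R-\mathcal T(u)|\lesssim\eta^3t^{-2}\gamma^{-1/2}s^{-3/2}\lesssim\varepsilon\Lambda$. From (5), (9) and (11),
$$u=\mathcal E\big(Q_{\rm res}+\mathcal T(u)\big)+O(\varepsilon\omega).$$

The function $d$ is convex and positively homogeneous, and $\mathcal E$ has a nonnegative kernel. Hence $d(\mathcal Ef)\le\mathcal E(d(f))$. Let $\pi u$ be the point of $\mathcal C$ nearest to $u$, so that $|\pi u|\le|u|$. By (F2),
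$$d(\mathcal T(u))\le|\mathcal T(u)-\mathcal T(\pi u)|\lesssim\eta^2t^{-2}d(u).$$
On any region $s\le s_2<s_1$, the finite number $\mathcal D=\sup d(u)/\omega$ therefore satisfies $\mathcal D\lesssim\varepsilon+\eta^2\mathcal D$. This proves (16).

### Step 6. The bound (B5)

Fix $|Z|\le59$ and a ray, and let $s_*=\gamma^{100}$. For $s\le s_*$, (8) and (13) already give
$$s^{3/2}|\widehat{Zv}|\lesssim\varepsilon\gamma^{-3/2+100\kappa}\le\varepsilon\gamma^{-5/4}.\tag{17}$$
It remains to treat $s\ge s_*$.

Set $\tilde v=v-m^{-2}Q^K_{uu}[u]$. After substituting the equation for $\Box u$, the expression $(\Box+m^2)\tilde v-P(u,\partial)v$ consists of products of two factors that are not bare, terms of order at least three, and $f_0$.

Now apply $Z$. Commuting $Z$ with $P(u,\partial)$ produces more products of two factors that are not bare. If $j\ge1$, it also produces terms $L^{J_1}u\cdot Z_2v$ with total rank at most $j$ and $|Z_2|\le|Z|-5+2$. Estimate these by (B4) and (B5), and everything else by (8):
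$$(\Box+m^2)Z\tilde v=P(u,\partial)Zv+O\big(\varepsilon s^{-3+3\kappa}+\mathbf 1_{j\ge1}\varepsilon\gamma^{-5/4}s^{-5/2+j\delta}\big).\tag{18}$$

Write $'$ for $\partial_\perp$, and define
$$W=s^{3/2}Z\tilde v,\qquad a=e^{-ims}(W-im^{-1}W'),\qquad\mathbf P_{kl}=P_{kl}(u,im_ly).$$
By (8), (12) and (13),
$$e^{ims}a=s^{3/2}\widehat{Zv}+O(\varepsilon s^{-1/2+2\kappa}),\quad|a|\lesssim\varepsilon s^\kappa,\quad|\mathbf P|\lesssim\gamma^2s^{-1},\quad|\mathbf P'|\lesssim\gamma^2s^{-3/2+\kappa}.$$
Let
$$R_n=\varepsilon\gamma^ns^{-5/4}+\mathbf 1_{j\ge1}\varepsilon\gamma^{-5/4}s^{-1+j\delta}.$$
Then (14), (15) and (18) give
$$a'=-im^{-1}e^{-ims}(W''+m^2W)=-im^{-1}e^{-ims}\operatorname{Re}(\mathbf Pe^{ims}a)+O(R_3).$$
In particular $|a'|\lesssim\varepsilon\gamma^3s^{-1+\kappa}$. Expanding the real part,
$$a'=\mathcal M(y,u)a+\sum_\lambda e^{i\lambda s}c_\lambda+O(R_3).$$
The sum runs over the nonzero numbers $\lambda=\pm m_l-m_k$. Each $c_\lambda$ is bilinear in $(\mathbf P,\overline{\mathbf P})$ and $(a,\bar a)$, with constant coefficients. So $|c_\lambda|\lesssim\varepsilon\gamma^2s^{-1+\kappa}$ and $|c_\lambda'|\lesssim\varepsilon\gamma^5s^{-5/4}$.

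The corrected amplitude $b=a-\sum_\lambda(i\lambda)^{-1}e^{i\lambda s}c_\lambda$ therefore satisfies
$$b'=\mathcal M(y,u)b+O(R_5),\qquad\big|e^{ims}b-s^{3/2}\widehat{Zv}\big|\lesssim\varepsilon\gamma^2s^{-1/4}.\tag{19}$$
We claim that, for a Hermitian norm which is constant along the ray and uniformly equivalent to the standard one,
$$(|b|^2)'\le Ch|b|^2+CR_5|b|,\qquad\int_{s_*}^{s_1}h\,ds\lesssim1.\tag{20}$$

*If (F) holds*, use the norm given by $H(y)$. Since $\mathcal M$ is linear in $U$,
$$\mathcal M(y,u)=\mathcal M(y,\pi u)+O(\gamma^2d(u)).$$
By (F3) and (16) we may take $h=\gamma^2s^{-1-\theta}$. Its integral is $O(\gamma^{2-100\theta})=O(1)$.

*If $\eta^2\log s_1\le1$*, use the standard norm. The second-order part of $P$ has symmetric coefficient matrices, so its contribution to $\mathcal M$ is skew-Hermitian. Thus $|\mathcal M+\mathcal M^*|\lesssim\gamma|u|$. By (12) we may take $h=\eta^2s^{-1}+\gamma s^{-1-\theta}$, and again (20) holds.

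By (17) and (19), $|b(s_*)|\lesssim\varepsilon\gamma^{-5/4}$. Also $\int_{s_*}^sR_5\lesssim\varepsilon\gamma^{-5/4}s^{j\delta}$. Gronwall's inequality and (19) give
$$|Zv|\lesssim\varepsilon\gamma^{-5/4}s^{-3/2+j\delta}.$$
This improves (B5) and proves Proposition 5.

The decay of $u$ and $\partial u$ in Theorem 2 follows from (B4) and (B3). For $v$, use $m^2v=-\Box v+\mathcal N^K+f_0$ and $|\Box v|\lesssim\gamma^{-2}|\partial^2v|+t^{-1}|L\partial v|$. With (B5), (4) and (8), these give $|v|\lesssim\varepsilon t^{-3/2}$. Theorems 1 and 2 are proved. ∎

## 4. Proof of Theorem 3

In this section there is no cutoff, and $\mathcal E$ is the retarded solution operator with zero data at the initial time.

**Lemma 6.** Let $n$ and $J$ be smooth, with $|J|\le n$ and $\partial_tn+\operatorname{div}J\ge0$. Let $h>0$, with $t-h$ no earlier than the initial time.

(i) The integral of $n(t-h)$ over a ball or spherical shell is at most the integral of $n(t)$ over its $h$-neighbourhood.

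(ii) $\displaystyle\mathcal En(t,x)\ge\frac1{8\pi h}\int_{|x-x'|\le h}n(t-h,x')\,dx'$.

*Proof.* Part (i) is the divergence theorem on the domain of influence. For (ii), the divergence theorem on the backward cone gives
$$\int_{|x-x'|\le h}n(t-h,x')\,dx'\le2\int_{|x-x'|\le h}n(t-|x-x'|,x')\,dx'.$$
Kirchhoff's kernel $(4\pi|x-x'|)^{-1}$ is at least $(4\pi h)^{-1}$ on this set. ∎

### 4.1 Proof of (a)

Move the initial time to $t=1$, so that the solution is supported in $r\le t$. The function $\Psi=(\partial_t+D)\psi-u\psi$ solves $(\partial_t-D)\Psi=0$ with zero data, so it vanishes. Hence $n=|\psi|^2$ and $J^a=\psi^*\alpha^a\psi$ satisfy
$$\partial_tn+\operatorname{div}J=2un,\qquad|J|\le n,\qquad u=\mathcal En\ge0.$$

**Radial symmetry.** Consider spinors of the form $(f(r)e_1,\ g(r)(\boldsymbol\sigma\cdot x)e_1)$, where $e_1=(1,0)^T$ and $\boldsymbol\sigma$ denotes the Pauli matrices. This class is preserved by $D$ and by radial Fourier multipliers, hence by $e^{-tD}$. It is also preserved by multiplication by radial functions. On this class $|\psi|^2=|f|^2+r^2|g|^2$ is radial. Picard iteration and uniqueness show that $n$ and $u$ are radial.

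Put $\rho=4\pi r^2n$ and $M(t)=\int_0^t\rho\,dr$. Then $M'=2\int u\rho\,dr\ge0$, and $M(1)=c_0\varepsilon^2$ with $c_0>0$.

**A lower bound for $u$.** We claim that for $0<r\le t$,
$$u(t,r)\ge\frac1{16\pi t^2}\int_0^{t-1}\!\int_{|r-r'|\le h}\rho(t-h,r')\,dr'\,dh.\tag{21}$$
The radial solution formula is
$$u(t,r)=\frac1{8\pi}\int_0^{t-1}\!\int_{|r-r'|\le h\le r+r'}\frac{\rho(t-h,r')}{rr'}\,dr'\,dh.$$
So the part of the double integral in (21) where $r+r'\ge h$ is at most $8\pi t^2u$.

For the other part, the ball $\{r'\le h-r\}$ lies within distance $h$ of any point of radius $r$. Lemma 6(ii) gives $\int_0^{h-r}\rho(t-h,r')\,dr'\le8\pi tu$. Integration in $h$ again gives at most $8\pi t^2u$. This proves (21).

**A counting argument.** We claim that for $0<h\le t-1$,
$$\iint_{|r-r'|\le h}\rho(t,r)\rho(t-h,r')\,dr'\,dr\ge\frac h{9t}M(t-h)^2.\tag{22}$$
Cover $[0,t-h]$ by at most $t/h$ consecutive intervals $I$ of length $h$. Let $M_I$ be the mass of $\rho(t-h)$ in $I$. Divide $I$ into three consecutive intervals, each of mass $M_I/3$.

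Suppose $r$ is within distance $h$ of the middle interval. Then $[r-h,r+h]$ meets the middle interval and has length $2h$, so it contains one of the two outer intervals. By Lemma 6(i), the set of such $r$ has $\rho(t)$-mass at least $M_I/3$. Thus the points $r'\in I$ contribute at least $M_I^2/9$ to (22). Summing over $I$ and applying Cauchy–Schwarz proves (22).

**Blow-up.** Combining (21) and (22),
$$M'(t)\ge\frac1{72\pi t^3}\int_1^t(t-\tau)M(\tau)^2\,d\tau.$$
If $M(T)\ge\mu$, then $M'(t)\ge\mu^2(t-T)^2/(144\pi t^3)$ for $t\ge T$. As long as the solution exists, it follows that
$$M(Te^\ell)\ge\mu+c\mu^2\min(\ell,\ell^3),$$
with an absolute constant $c>0$. So $M$ reaches $2\mu$ by the time $\log t$ has increased by $(c\mu)^{-1}+(c\mu)^{-1/3}$.

The sum of these increments over $\mu=2^kM(1)$, $k\ge0$, is at most $C\varepsilon^{-2}$. Since $M$ is bounded on compact subintervals of the interval of existence, $T_\varepsilon\le\exp(C\varepsilon^{-2})$. ∎

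### 4.2 Proof of (b) and (c)

Suppose there is a global smooth solution. In case (b), put $u_1=u$, $u_2=\mathcal E(u^3)$ and $V=u_1$. In case (c), put $V=u_2$. Write $e=e(v)$.

The negative part of $u_1$ satisfies $u_1^-\le\mathcal E((u_1^-)^3)$, so it vanishes by Gronwall's inequality. In both cases, therefore,
$$0\le u_2\le V\le u_1,\qquad\partial_te-\operatorname{div}(2v_t\nabla v)=2Vv_t^2\ge0.\tag{23}$$

**Upper bounds.** Let $0\le\zeta\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $T\ge1$ put $I_T=\iint(e+u_1^3)\,\zeta(t/T)^3$. The integrand is supported in a set of volume $O(T^4)$. Test the equation for $u_1$ with $\zeta(t/T)^3$ and use Hölder's inequality:
$$I_T\lesssim T^{-2}\iint u_1\zeta(t/T)\lesssim T^{2/3}I_T^{1/3}.$$
Hence $I_T\lesssim T$. The energy $\int e\,dx$ is nondecreasing by (23), so it must be bounded. In particular $\|v(t)\|_{L^3}$ is bounded, and Hölder's inequality gives $\int_0^T\!\int Vv^2\lesssim T$. Using (23) and a dyadic sum,
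$$\int_0^\infty\!\!\int Vv_t^2<\infty,\qquad\int_1^\infty\!\!\int t^{-2}Vv^2<\infty.\tag{24}$$

**A lower bound for $V$.** The data for $v$ are nonzero. After a translation in $x$, there is $b>0$ such that $e>0$ on $[0,4b]\times\{r\le b\}$. Lemma 6(ii), with $n=e$ and $h=t$, gives $u_1\ge c/t$ for $t-r\ge b$.

For $\tau_-=t-r\ge2b$, apply (3) to the radial minorant $c^3t^{-3}\mathbf 1_{t-r\ge b}$ of $u_1^3$. Restrict the inner integral to $\tau_-'\in[\tau_-/2,3\tau_-/4]$, where $r'\ge\tau_+'/8$ and $t'\le\tau_+'$. This gives
$$ru_2\gtrsim\tau_-\int_{\tau_-}^{\tau_+}z^{-2}\,dz=2r/\tau_+.$$
Thus
$$V\gtrsim t^{-1}\qquad\text{for }t-r\ge2b.\tag{25}$$

**A contradiction.** Let $\chi=\chi(t-r)$ be smooth and nondecreasing, equal to $0$ for $t-r\le2b$ and to $1$ for $t-r\ge3b$. For $t\ge4b$, (23) gives
$$\frac d{dt}\int\chi e\,dx\ge\int\chi'\big((v_t+v_r)^2+v^2\big)dx.$$
So $\int\chi e\,dx$ is bounded below by a positive constant. It is also bounded above. Consequently, on $t\ge4b$,
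$$\iint\frac\chi te=\infty,\qquad\iint\chi'\big((v_t+v_r)^2+v^2\big)<\infty.\tag{26}$$

On the other hand, the equation for $v$ gives the identity
$$
\frac\chi te=\frac\chi t\big(2v_t^2+Vvv_t\big)+\frac{\chi'}tv(v_t+v_r)-\frac\chi{t^2}vv_t-\partial_t\Big(\frac\chi tvv_t\Big)+\operatorname{div}\Big(\frac\chi tv\nabla v\Big).
$$
Integrate over $[4b,T]\times\mathbb R^3$. Each term on the right is bounded uniformly in $T$:

- $\chi v_t^2/t$, by (25) and (24);
- $\chi Vvv_t/t$, by Cauchy–Schwarz and (24);
- the $\chi'$ term, by the second statement in (26);
- the remaining terms, because the energy is bounded.

This contradicts the first statement in (26). ∎
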